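# Global well-posedness and scattering at the critical regularity for defocusing NLS on ℝ² with high powers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every integer $k\ge15$, the equation $iu_t+\Delta u=|u|^{2k}u$ on $\mathbb R^2$ is globally well-posed in the scaling-critical space $\dot H^{1-1/k}$, and every solution with data in $H^{1-1/k}$ scatters. No smallness, symmetry or a priori bound is assumed. For $5\le k\le14$ the same holds under a critical Besov condition.

## 1. Introduction

Let $k\ge2$ be an integer and consider
$$i\partial_tu+\Delta u=F(u):=|u|^{2k}u,\qquad u(0)=\phi,\qquad x\in\mathbb R^2. \tag{1}$$
Throughout, $p=2k+1$ and $s=1-1/k$. The scaling $u^\lambda(t,x)=\lambda^{-1/k}u(t/\lambda^2,x/\lambda)$ preserves (1) and the $\dot H^s$ norm.

**Previous results.** Nakanishi [N] proved scattering in $H^1$. Colliander, Grillakis and Tzirakis [CGT] proved global well-posedness and scattering in $H^\rho$ for $\rho>1-\frac1{4k-3}$. Dodson [D1] reached every $\rho>s$ for radial data. The best known result, due to Wang [W], covers every $\rho>s$ for general data. It followed the analogous theorem of Su and Zhao [SZ] for the cubic equation on $\mathbb R^3$.

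Both [W] and [SZ] leave the critical regularity open. At $\rho=s$, Yu [Y] proved scattering for $k=2$ assuming that the critical norm stays bounded. For related equations, Dodson [D2] treated data in smaller critical spaces.

We prove the endpoint result for large $k$.

**Theorem 1.** *Let $k\ge15$.*

*(a) For every $\phi\in\dot H^s(\mathbb R^2)$, the solution of (1) is global.*

*(b) For every $\phi\in H^s(\mathbb R^2)$, there are $\phi_\pm\in H^s$ such that $\|u(t)-e^{it\Delta}\phi_\pm\|_{H^s}\to0$ as $t\to\pm\infty$.*

Let $\phi_N$, $N\in2^{\mathbb Z}$, denote the Littlewood–Paley pieces of $\phi$.

**Theorem 2.** *Let $r=1$ if $10\le k\le14$, and $r=1/9$ if $5\le k\le9$. Then (a) and (b) hold for data that also satisfy $\sum_{N\ge1}\|\phi_N\|_{\dot H^s}^r<\infty$.*

This condition holds in every $H^\rho$ with $\rho>s$, so we strictly extend the class of data in [W] for all $k\ge5$. We claim nothing new for $k\le4$, and we do not prove scattering for data of infinite mass.

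**Method.** For $\phi\in\dot H^s$, square summability provides arbitrarily large frequencies $N$ near which $\phi$ has critical size at most $(\log N)^{-1/2}$. Proposition 3 shows that this logarithmic smallness controls the truncated energy for a time longer than any power of $N$.

To prove it, we decompose $u$ into unit frequency squares. The piece at frequency $n$ behaves like a free wave on time intervals of length $\exp(|n|^\gamma)$. Dispersion then makes its amplitude exponentially small, apart from a term that is square integrable in time. This smallness in turn yields the free behaviour.

Truncated energies come from the $I$-method [CKSTT], and long-time estimates for high frequencies from [D1]. Pairing high-frequency mass with low-frequency energy is an idea of [SZ], adapted to the plane in [W]. Lemma 6 is a version of it in which the two frequency ranges are only a bounded distance apart.

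**Quoted results.** Besides the Strichartz, Sobolev–Besov and fractional Leibniz inequalities, we use the following.

* *Local theory* [CW, T]. For $\phi\in\dot H^s$ there is a unique maximal solution, continuous in $\dot H^s$, with $|\nabla|^su$ locally in time in the Strichartz spaces. It depends continuously on $\phi$ on compact time intervals. It extends past any finite time up to which its $L^{4k}_{t,x}$ norm is finite. The same holds in $H^s$, where mass is conserved. Schwartz data give global solutions that are continuous in every $H^m$.
* *The Christ–Kiselev lemma* [CK]. If an operator-valued kernel $K(t,t')$ is bounded from $L^{q_1}_t$ to $L^{q_2}_t$ and $q_1<q_2$, then so is its restriction to $t'<t$.
* *The correlation estimate* [CGT]. Solutions of (1) satisfy
$$\|u\|_{L^4_tL^8_x}^2\lesssim\|u\|_{L^\infty_tL^2_x}\|u\|_{L^\infty_t\dot H^{1/2}_x}.\tag{2}$$

## 2. The main estimate

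### Parameters

Fix the following numbers.

| $k$ | $r$ | $\theta$ | $\gamma$ | $\Lambda$ |
|---|---|---|---|---|
| $k\ge15$ | $2$ | $3/10$ | $9/16$ | $k/2-9/5$ |
| $10\le k\le14$ | $1$ | $9/20$ | $5/13$ | $73/10$ |
| $5\le k\le9$ | $1/9$ | $5/6$ | $1/13$ | $29$ |

Put $q=2/\theta$, $\beta=1-\theta$, $\nu=\frac{k-2}{k+1}$ and $\sigma=1-3/p$. In each row,
$$\theta k>4,\qquad\gamma<\beta\nu,\qquad \max\Big\{\frac2\theta-1,\ 2+\frac2\gamma,\ \frac{k+1}3\Big\}<\Lambda<\frac kr-\frac1\gamma.\tag{3}$$
For a large parameter $\ell$, set
$$\varepsilon=\ell^{-\Lambda/k},\quad\varepsilon_0=\ell^{-\delta}\varepsilon,\quad M_0=\lceil\ell^{1/\gamma}\rceil,\quad M=p(M_0+1),\quad M_1=2p(M+1).$$
By (3), we can fix $\delta>0$ so small that
$$\ell^{1-\theta/2}\varepsilon^{\theta k/2}+\ell M\varepsilon^{k/2}+\ell\varepsilon^{3k/(k+1)}\lesssim\ell^{-\delta},\tag{4}$$
$$(1+\delta)\Big(\frac{\Lambda+1/\gamma}k+\delta\Big)<\frac1r.\tag{5}$$
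Implicit constants never depend on $\ell$. We write $A\lessapprox B$ for $A\le C(\log\ell)^CB$.

Put $\tau_m=\exp(m^\gamma)$. Then $\tau_{m+1}\le e\tau_m$ and $\tau_{M_0}\ge e^\ell$. For $n\in\mathbb Z^2$, let $|n|$ be the maximum norm and $\tau_n=\tau_{|n|}$.

"Spectrum" means spatial Fourier support, with $\nabla$ having symbol $i\xi$. Fix an even, nonnegative $\chi\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. Let $P_n$ have symbol $(\chi\otimes\chi)(\xi-n)$, and put
$$P_\Omega=\sum_{n\in\Omega}P_n,\qquad S_m=\sum_{|n|\le m}P_n,\qquad E(f)=\int|\nabla f|^2+\frac{|f|^{p+1}}{k+1}\,dx.$$
The symbol of $S_m$ equals $1$ on $[-m,m]^2$ and is supported in $(-m-1,m+1)^2$.

**Proposition 3.** *There is $\eta_0>0$ such that the following holds for all large $\ell$. Suppose that $\phi$ is Schwartz and that $\phi^\sharp=(1-S_M)\phi$ satisfies*
$$E(S_{M_1}\phi)\le\varepsilon_0^2,\qquad M\|\phi^\sharp\|_2+\|\phi^\sharp\|_{H^\sigma}\le\varepsilon_0,\qquad\|\phi^\sharp\|_{H^s}\le\eta_0.$$
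*Then on $[0,e^\ell]$ we have $E(S_{M_1}u(t))\le\varepsilon^2$ and*
$$\|(1-S_M)u\|_{L^\infty_tH^s_x\,\cap\, L^{q_1}_tL^{q_2}_x}\lesssim_{q_1,q_2}1$$
*whenever $4\le q_1<\infty$, $2\le q_2<\infty$ and $0\le1-\frac2{q_1}-\frac2{q_2}\le s$.*

The proof occupies the rest of this section and §§3–6. All time intervals lie in $[0,T]$, where $T\le e^\ell$. Write
$$v=P_0u,\quad u_n=P_nu,\quad U=S_Mu,\quad V=S_{M_1}u,\quad w=u-U,\quad f_n(t)=\|u_n(t)\|_\infty.$$
The index of $u_n$ and $f_n$ always ranges over $0<|n|\le M_1$.

### Spacetime norms

Define
$$\omega=e^{-\ell}+\varepsilon^{-2}|v|^{k+2}*\langle x\rangle^{-3}.$$
Then $\omega(t,x+y)\lesssim\langle y\rangle^3\omega(t,x)$. Since $v$ has spectrum in a fixed square, Jensen's inequality gives $|v|^{k+2}\lesssim\varepsilon^2\omega$.

With $\square$ ranging over the unit lattice squares, put $\|z\|_{\mathcal U}=\sup_\square\|z\|_{L^2(\square)}$ and $\|z\|_{\mathcal U'}=\sum_\square\|z\|_{L^2(\square)}$. On a time interval, by default $[0,T]$, define
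$$\|z\|_{X_0}=\|\omega^{1/2}z\|_{L^2_{t,x}}+\ell^{-1/2}\|z\|_{L^2_t\mathcal U},\qquad\|z\|_X=\|z\|_{X_0}+\|z\|_{L^\infty_tL^2_x}+\|z\|_{L^4_{t,x}},$$
$$\|G\|_{X'}=\inf_{G=G_1+G_2+G_3}\Big(\|\omega^{-1/2}G_1\|_{L^2_{t,x}}+\ell^{1/2}\|G_2\|_{L^2_t\mathcal U'}+\|G_3\|_{L^{4/3}_{t,x}}\Big).$$
These norms are monotone in the modulus, and $\iint|z||G|\le\|z\|_X\|G\|_{X'}$. We use four elementary facts.

**(F1)** Translation by $y$ has norm $O(\langle y\rangle^2)$ on these spaces. Hence on them, and on Lebesgue spaces, $\|\partial^\alpha P_n\|\lesssim\langle n\rangle^{|\alpha|}$ and $\|\partial^\alpha S_m\|\lessapprox m^{|\alpha|}$ for $1\le m\le M_1$. Indeed, the kernel of $S_m$ is a fixed Schwartz function times two Dirichlet kernels. Also $\|P_nz\|_{\mathcal U'}\lesssim\|z\|_1$ and $\|P_nz\|_\infty\lesssim\|P_nz\|_{\mathcal U}$.

**(F2)** $P_\Omega$ is bounded on $L^2(\omega^{-1}dx)$ and on $\mathcal U'$, uniformly in $\Omega$. Indeed, each derivative of its symbol is uniformly bounded, so $\|1_\square P_\Omega1_{\square'}\|_{2\to2}\lesssim\langle\operatorname{dist}(\square,\square')\rangle^{-10}$.

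**(F3)** $\|\sum_nP_nz_n\|_{X_0}^2\lesssim\sum_n\|P_nz_n\|_{X_0}^2$. To see this, let $\zeta_\square$ be translates of a Schwartz function with compact spectrum, with $\zeta_\square\ge1$ on $\square$. Almost orthogonality gives $\|\sum P_nz_n\|_{L^2(\square)}^2\lesssim\sum\|\zeta_\square P_nz_n\|_2^2$. Now take the supremum, or the $\omega$-weighted sum, over $\square$.

**(F4)** By unitarity and the dispersive estimate,
$$\|e^{it\Delta}\|_{\mathcal U'\to\mathcal U}+\|e^{it\Delta}P_n\|_{L^1\to L^\infty}\lesssim\langle t\rangle^{-1}.$$
Since $\int_0^T\langle t\rangle^{-1}dt\lesssim\ell$, the $TT^*$ argument gives $\|e^{it\Delta}f\|_{L^2_t\mathcal U}\lesssim\ell^{1/2}\|f\|_2$.

For $0<\rho<1$, put $d_yz=z(\cdot+y)-z$ and
$$\|z\|_{X^\rho}=\|z\|_X+\Big(\int_{|y|\le1}\|d_yz\|_X^2\,\frac{dy}{|y|^{2+2\rho}}\Big)^{1/2}.$$
The $X$ norm controls the admissible Strichartz norms with time exponent at least $4$. Minkowski's inequality and Besov embedding therefore give
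$$\|z\|_{L^\infty_tH^\rho_x}+\|z\|_{L^{q_1}_tL^{q_2}_x}\lesssim\|z\|_{X^\rho}\tag{6}$$
for $4\le q_1<\infty$, $2\le q_2<\infty$ and $0\le1-\frac2{q_1}-\frac2{q_2}\le\rho$.

### A norm for the amplitudes

For a function $b$ of time, extended by zero outside $[0,T]$, put
$$\|b\|_{Y_n}=\tau_n^{\beta/2}\Big(\|b\|_{L^\infty}+\sup_{|I|\le\tau_n}\|b\|_{L^q(I)}\Big).$$
Since $\beta/2+1/q=1/2$, Hölder's inequality and subdivision of intervals give
$$\sup_{|I|\le\tau_n}\|b\|_{L^2(I)}\le\|b\|_{Y_n},\qquad\|b\|_{Y_n}\lesssim(1+\tau_n/\tau_{n'})^{1/2}\|b\|_{Y_{n'}}.\tag{7}$$
For a family $(g_n)_{0<|n|\le M_1}$ of nonnegative functions, define
$$\|(g_n)\|_Z=\inf\Big\{\ell^{-1/2}\Big(\sum_n|n|^2\|a_n\|_{L^2}^2\Big)^{1/2}+\sup_n|n|^2\|b_n\|_{Y_n}\Big\},$$
where the infimum is over $a_n,b_n\ge0$ with $g_n\le a_n+b_n$ on $[0,T]$. By (7) and Minkowski's inequality,
$$\sum_n|n|^2\sup_{|I|\le\tau_n}\|g_n\|_{L^2(I)}^2\lessapprox\ell\|(g_n)\|_Z^2,\qquad\|(\langle t\rangle^{-1}*g_n)\|_Z\lesssim\ell\|(g_n)\|_Z.\tag{8}$$

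### The bootstrap

We choose $\eta$ small depending on $k$, then $\eta_0\ll\eta$, and finally $\ell$ large. Assume that on $[0,T]$:

* **(B1)** $E(V(t))\le\varepsilon^2$.
* **(B2)** $\|(f_n)\|_Z\le\varepsilon$.
* **(B3)** $\|u_n\|_{X(I)}\le\varepsilon/|n|$ whenever $|I|\le\tau_n$.
* **(B4)** $M\|w\|_X+\|w\|_{X^\sigma}\le\varepsilon$ and $\|w\|_{X^s}\le\eta$.

Since $u$ is smooth, these quantities are continuous in $T$, and the bounds hold for small $T$. For (B2), this follows by placing a short additional time interval in $a_n$. We will improve each bound by a factor of two. By continuity and (6), this proves Proposition 3.

## 3. Estimates for the nonlinearity

By (B1), at each time
$$\|v\|_{p+1}^{p+1}+\sum_n|n|^2\|u_n\|_2^2\lesssim\varepsilon^2,\qquad\sum_n\|u_n\|_2\lessapprox\varepsilon,\qquad\|v\|_\infty\lessapprox\varepsilon.\tag{9}$$
For the last bound, split $v$ at frequency $\varepsilon^k$. Bernstein's inequality from $L^{p+1}$ bounds the lower part by $C\varepsilon$, and the upper part is $\lessapprox\|\nabla v\|_2$.

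For dyadic $A\lessapprox\varepsilon$, let $1_A$ be the indicator of $\{A/2<|v|\le A\}$. At each time this set has measure $O(\varepsilon^2A^{-2k-2})$, so
$$\|1_A|v|^{2k}\|_1\lesssim\varepsilon^2A^{-2},\qquad\|\omega^{-1/2}1_A|v|^{2k}\|_2\lesssim\varepsilon^2A^{k/2-2}.\tag{10}$$
Since $k>4$, summation gives $\|\omega^{-1/2}|v|^{2k}\|_2\lessapprox\varepsilon^{k/2}$.

Put $g=\sum_n|u_n|$ and $W=|v|+g$. By (9), $\sum_\square\|g\|_{L^\infty(\square)}^2\lessapprox\varepsilon^2$, and $|S_mu|\le W\lessapprox\varepsilon$ for $m\le M_1$. For $j\in\{2k-1,2k\}$ we have $|v|^j\lessapprox\varepsilon^{j-k}\omega$ and $\sum_\square\|g^j\|_{L^\infty(\square)}\lessapprox\varepsilon^j$. As $\ell\varepsilon^k\le1$, it follows that on any interval
$$\begin{gathered}\|W^jz\|_{X'}\lessapprox\varepsilon^{j-k}\|z\|_{X_0},\qquad\iint W^j|z|^2\lessapprox\varepsilon^{j-k}\|z\|_{X_0}^2,\\ \|W^{2k}z\|_{L^2_tL^1_x}\lessapprox\varepsilon^{k/2}\|z\|_{X_0}.\end{gathered}\tag{11}$$
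The same bounds hold for $W(\cdot+y)$ when $|y|\le1$.

By (6) and (B4),
$$\|w\|_{L^{2p}_tL^p_x}+\|w\|_{L^{q_1}_{t,x}}\lesssim\varepsilon\quad(4\le q_1\le4p/3),\qquad\|w\|_{L^{4k}_{t,x}}\lesssim\eta.\tag{12}$$
Let $D=F(u)-F(U)$. Since $|D|\lesssim W^{2k}|w|+|w|^p$ and $M\varepsilon^k\le1$,
$$\|D\|_{X'}\lessapprox\varepsilon^{k+1}/M,\qquad\|D\|_{L^2_tL^1_x}\lessapprox\varepsilon^{k/2+1}/M.\tag{13}$$

Now expand $F(U)$ using $U=v+\sum_{0<|n|\le M}u_n$. Up to conjugations, each term is a product $v^{p-j}u_{n_1}\cdots u_{n_j}$. It is annihilated by $P_n$ unless
$$|n\pm n_1\pm\dots\pm n_j|\le p,\tag{14}$$
where the signs are determined by the conjugations. For $p<|n|\le M_1$ we may therefore write
$$P_nF(u)=P_n(L_n+H_n),\qquad H_n=Q_n+D.$$
Here $L_n$ collects the terms satisfying (14) with $j=1$, and $Q_n$ those with $j\ge2$. Set $H_n=0$ for $|n|\le p$. Writing $n'\sim n$ when $\min_\pm|n\pm n'|\le p$, we have
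$$|L_n|\lesssim|v|^{2k}\sum_{n'\sim n}|u_{n'}|.\tag{15}$$
Thus (11) and (B3) give, for $|I|\lesssim\tau_n$,
$$\|L_n\|_{X'(I)}\lessapprox\varepsilon^{k+1}/|n|,\qquad\|L_n\|_{L^2(I;L^1)}\lessapprox\varepsilon^{k/2+1}/|n|.\tag{16}$$

From now on, fix a decomposition $f_n\le a_n+b_n$ for which the expression defining the $Z$ norm is at most $2\varepsilon$.

**Lemma 4.** $\big\|(\|H_n\|_{L^1_x})\big\|_Z\lessapprox\varepsilon_0/\ell$.

*Proof.* By (13) and (4), $D$ contributes $\lessapprox\ell^{-1/2}M\varepsilon^{k/2+1}\lesssim\varepsilon_0/\ell$.

Consider a term $\Pi$ of $Q_n$, labelled so that $|n_1|$ is largest. Put $\mu_n=\|u_n\|_2$. Apply Hölder's inequality with $v$ in $L^{p+1}$, any one factor $u_{n_i}$ in $L^\infty$, and the other factors with exponent $\frac{(j-1)(p+1)}{j+1}\ge\frac{p+1}3$. Together with Bernstein's inequality, this gives
$$\|\Pi\|_1\lesssim\varepsilon^{\frac{p-j}{k+1}}f_{n_i}\prod_{l\ne i}\|u_{n_l}\|_{(p+1)/3},\qquad\|u_n\|_{(p+1)/3}\le f_n^\nu\mu_n^{1-\nu}\lesssim\mu_n.$$
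At a given time, either $f_{n_i}\le2a_{n_i}$ for some $i$, or $f_{n_l}\le2b_{n_l}\lesssim\varepsilon\tau_{n_l}^{-\beta/2}$ for every $l$. Hence
$$\|\Pi\|_1\lesssim\varepsilon^{\frac{p-j}{k+1}}\Big(\sum_ia_{n_i}\prod_{l\ne i}\mu_{n_l}+\varepsilon^{j-1}b_{n_1}\prod_{l\ge2}\tau_{n_l}^{-\beta\nu/2}\Big).\tag{17}$$
We sum the two terms in parentheses over (14).

For the first, write $\|x\|_*^2=\sum|n|^2|x_n|^2$, so that $\sum|x_n|\lessapprox\|x\|_*$. Since $|n|\lesssim|n_1|$, Young's inequality at fixed time bounds the $\|\cdot\|_*$ norm of the sum by
$$\lessapprox\|a(t)\|_*\|\mu(t)\|_*^{j-1}\lesssim\varepsilon^{j-1}\|a(t)\|_*.$$
Its $Z$ norm is therefore $\lessapprox\varepsilon^j$.

For the second, concavity and the maximality of $|n_1|$ give
$$|n|^\gamma\le|n_1|^\gamma+\gamma|n_1|^{\gamma-1}\Big(p+\sum_{l\ge2}|n_l|\Big)\le|n_1|^\gamma+\gamma\sum_{l\ge2}|n_l|^\gamma+p.$$
By (7), $\|b_{n_1}\|_{Y_n}\lesssim\varepsilon|n|^{-2}\prod_{l\ge2}\tau_{n_l}^{\gamma/2}$. Given $n,n_2,\dots,n_j$, there are $O(1)$ choices of $n_1$. The sum over $n_2,\dots,n_j$ converges because $\gamma<\beta\nu$. So this term has $Z$ norm $\lesssim\varepsilon^j$.

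Finally, for $j\ge2$, (4) gives $\varepsilon^{j+(p-j)/(k+1)}\le\varepsilon^{1+3k/(k+1)}\lesssim\varepsilon_0/\ell$. ∎

## 4. Local conservation of truncated energy

For $p+2\le m\le M_1$, define
$$e_m=|\nabla S_mu|^2+\frac{|V|^{p+1}}{k+1},\qquad\Theta_m=|V|^{2k}|\nabla(V-S_mu)|^2,\qquad R=S_{M_1}F(u)-F(V).$$
Note that $\int e_m\le E(V)\le\varepsilon^2$. If $(i\partial_t+\Delta)z=G$, then
$$\partial_t|z|^2+2\operatorname{div}\operatorname{Im}(\bar z\nabla z)=2\operatorname{Im}(\bar zG).\tag{18}$$
Apply (18) to each $\partial_lS_mu$. Apply it also to $V$, and multiply by $|V|^{2k}$. Adding gives $\partial_te_m+\operatorname{div}J_m=\mathcal R+\mathcal R_m$, where
$$\begin{aligned}J_m&=2\sum_l\operatorname{Im}\big(\overline{\partial_lS_mu}\,\nabla\partial_lS_mu\big)+2\operatorname{Im}\big(\overline{F(V)}\nabla V\big),\\
\mathcal R&=2\operatorname{Im}\big(\nabla\bar V\cdot\nabla R+\overline{F(V)}R\big),\\
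\mathcal R_m&=2\operatorname{Im}\big(\nabla\overline{S_mu}\cdot\nabla S_mF(u)-\nabla\bar V\cdot\nabla S_{M_1}F(u)\big).\end{aligned}$$
Since $\|V\|_\infty$ is small, the second term of $J_m$ has modulus at most
$$2|V|^p|\nabla V|\le\frac{|V|^{p+1}}{k+1}+(k+1)|V|^{2k}|\nabla V|^2\le e_m+C\Theta_m.\tag{19}$$

**Lemma 5.** *Let $h(t,x)$ be real, with $|h|\le1$ and spectrum in $[-1,1]^2$. If $|I|\lesssim\tau_m$, then*
$$\int_0^T\Big|\int h\mathcal R\,dx\Big|dt\lessapprox\varepsilon^{k+2},\qquad\int_I\Big|\int h\mathcal R_m\,dx\Big|dt+\int_I\!\int\Theta_m\lessapprox\varepsilon\varepsilon_0.$$

*Proof.* Bernstein's inequality gives $|\nabla h|\lesssim1$. Put $K(z)=-\operatorname{div}(h\nabla z)+hF(z)$, so that $\int h\mathcal R=2\operatorname{Im}\int\overline{K(V)}R$. Write $V=U+w_1$ with $w_1=S_{M_1}w$. By (F1), $w_1$ obeys the bounds for $w$ up to powers of $\log\ell$.

Since $S_{M_1}F(U)=F(U)$, we have $R=S_{M_1}D-(F(V)-F(U))$. As in (13), $\|R\|_{X'}\lessapprox\varepsilon^{k+1}/M$. Also
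$$\|K(V)-K(U)\|_X\lessapprox M^2\|w\|_X\le M\varepsilon.$$
So $K(V)-K(U)$ contributes $\lessapprox\varepsilon^{k+2}$.

Since $S_{M_1}K(U)=K(U)$,
$$\int\overline{K(U)}R=\int\overline{K(U)}\big(F(U+w)-F(U+w_1)\big).$$
The terms linear in $w-w_1$ or its conjugate integrate to zero. Indeed, their coefficients have spectrum where $\max|\xi_i|\le(2p-1)(M+1)+1<M_1$, while $w-w_1$ has no spectrum in $(-M_1,M_1)^2$. The other terms are bounded by
$$C|K(U)|\sum_{z\in\{w,w_1\}}\big(W^{2k-1}|z|^2+|z|^p\big).$$
We have $\|K(U)\|_\infty\lessapprox M^2\varepsilon$. By (11) and (12), the spacetime integral is $\lessapprox M^2\varepsilon(\varepsilon^{k+1}M^{-2}+\varepsilon^p)\lesssim\varepsilon^{k+2}$. This proves the first estimate.

Next, $\int h\mathcal R_m$ is the sum of $-2\operatorname{Im}\int h\,\nabla\bar u_n\cdot\nabla P_{n'}F(u)$ over $m<\max(|n|,|n'|)\le M_1$. Only pairs with $|n-n'|\le2$ contribute, and for these $|n|,|n'|\ge m-1>p$. By (B3) and (16), the terms $L_{n'}$ contribute $\lessapprox M^2\varepsilon^{k+2}\lesssim\varepsilon\varepsilon_0$. By (8), (B2) and Lemma 4, the terms $H_{n'}$ contribute at most
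$$C\sum_{n,n'}|n||n'|\,\|f_n\|_{L^2(I)}\|H_{n'}\|_{L^2(I;L^1)}\lessapprox\varepsilon\varepsilon_0.$$
Finally, (11), (F3) and (B3) give $\int_I\int\Theta_m\lessapprox M^2\varepsilon^{k+2}\lesssim\varepsilon\varepsilon_0$. ∎

Take $h=1$ and $m=M_1$, for which $\mathcal R_m=0$. Since $\varepsilon^k\lesssim\ell^{-2-2\delta}$, we obtain
$$\sup_{[0,T]}E(V(t))\le2\varepsilon_0^2.\tag{20}$$
This improves (B1).

## 5. The linear estimate

**Lemma 6.** *Let $p+7\le m\le M_1$ and $\Omega\subset\{|n|\ge m\}$. Let $I$ have left endpoint $t_0$ and length at most $2\tau_m$. Then*
$$\Big\|e^{i(t-t_0)\Delta}P_\Omega f+\int_{t_0}^te^{i(t-t')\Delta}P_\Omega G(t')\,dt'\Big\|_{X(I)}\lesssim\|f\|_2+\|G\|_{X'(I)}.$$

*Proof.* By Fatou's lemma we may take $\Omega$ finite. Splitting it into four parts, which are treated symmetrically, we may assume that all its elements have first coordinate at least $m$.

*Step 1: a smoothing estimate.* Let $(i\partial_t+\Delta)z=G$, where $z$ has bounded spectrum in $\{\xi_1\ge m-1\}$. We claim that for any $t_1\in I$,
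$$\|\omega^{1/2}z\|_{L^2(I\times\mathbb R^2)}^2\lesssim\|z(t_1)\|_2^2+\int_I\!\int|z||G|=:\mathcal A.\tag{21}$$
By (18), $\sup_I\|z\|_2^2\le2\mathcal A$.

Let $\psi$ be a real multiple of $\sin(x/2)/x$ with $\int_{\mathbb R}\psi^2=1$. Put $\kappa=\psi^2*\psi^2$ and $\Phi(x)=\int_{-\infty}^x\kappa$. Then $\kappa$ is comparable to $\langle x\rangle^{-2}$, $0\le\Phi\le1$, and $\Phi$ has spectrum in $[-1,1]$. With $m'=m-5$, define
$$\mathcal I(t)=\iint\Phi(x_1-y_1)|z(t,x)|^2e_{m'}(t,y)\,dx\,dy,$$
so that $0\le\mathcal I\le2\varepsilon^2\mathcal A$. Write $[f](c)=\int\psi(x_1-c)^2f(x)\,dx$. Then
$$\begin{aligned}\mathcal I'={}&\int\Big(2[\operatorname{Im}\bar z\partial_1z]\,[e_{m'}]-[|z|^2]\,[J^1_{m'}]\Big)dc\\&+\iint\Phi(x_1-y_1)\Big(|z(x)|^2(\mathcal R+\mathcal R_{m'})(y)+2\operatorname{Im}(\bar zG)(x)\,e_{m'}(y)\Big)dx\,dy.\end{aligned}$$
Apply Lemma 5 with $h(t,y)=(2\mathcal A)^{-1}\int\Phi(x_1-y_1)|z(t,x)|^2dx$. It shows that the second line has time integral $O(\varepsilon^2\mathcal A)$.

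Multiplication by $\psi(x_1-c)$ enlarges spectra by at most $1/2$. Since $\psi$ is real, Plancherel's theorem and (19) give
$$2[\operatorname{Im}\bar z\partial_1z]\ge(2m-3)[|z|^2],\qquad[J^1_{m'}]\le(2m-7)[e_{m'}]+[e_{m'}]+C[\Theta_{m'}].$$
Integrating in time, and using Lemma 5 for $\Theta_{m'}$, we get
$$\int_I\iint\kappa(x_1-y_1)|z(x)|^2e_{m'}(y)\,dx\,dy\,dt\lesssim\varepsilon^2\mathcal A.\tag{22}$$

The fundamental theorem of calculus gives
$$\sup_{x_2}|v|^{k+2}\lesssim\int\big(|\nabla v|^2+|v|^{2k+2}\big)\,dx_2.$$
Since $v=P_0S_{m'}u=P_0V$, the integrand is $\lesssim e_{m'}*\langle x\rangle^{-3}$. Hence
$$\varepsilon^2\big(\omega(x)-e^{-\ell}\big)\lesssim\int\kappa(x_1-y_1)e_{m'}(y)\,dy.$$
Together with (22) and $|I|\le e^\ell$, this proves (21).

*Step 2: duality.* The homogeneous estimate follows from (21), (F4) and the Strichartz inequality. Call the two norms making up $X_0$, in order, $\mathcal K$ and $\mathcal E$. Let $\mathcal K'$ and $\mathcal E'$ be the corresponding parts of $X'$.

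Consider both the retarded and the advanced Duhamel operators, with the multiplier $P_\Omega$ included. They map $\mathcal K'\to\mathcal K$ by (21) and (F2), and $\mathcal E'\to\mathcal E$ by (F4) and (F2). Inserting the latter bound into (21) shows that they map $\mathcal E'\to\mathcal K$. By duality they map $\mathcal K'\to\mathcal E$.

In all remaining cases the time exponent of the source is strictly smaller than that of the target. These follow from the homogeneous estimate, its dual, and the Christ–Kiselev lemma. In the factorisation one uses the homogeneous estimate for all data with bounded spectrum in $\{\xi_1\ge m-1\}$, which (21) provides. ∎

## 6. Closing the bootstrap

Any bound $\lessapprox\varepsilon_0$ is $o(\varepsilon)$. For $|n|<p+7$ we have $\tau_n\lesssim1$. Since also $\omega\lesssim1$, (20) and Bernstein's inequality bound the contributions of these $n$ to (B2) and (B3) by $O(\varepsilon_0)$. So in the next two steps we take $|n|\ge p+7$.

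### Improving (B3)

Apply Lemma 6 with $\Omega=\{n\}$ and $m=|n|$. By (20), (16), (8) and Lemma 4, for $|I|\le\tau_n$,
$$\|u_n\|_{X(I)}\lesssim\frac{\varepsilon_0}{|n|}+\|L_n\|_{X'(I)}+\ell^{1/2}\|H_n\|_{L^2(I;L^1)}\lessapprox\frac{\varepsilon_0}{|n|}.$$
Here we replaced $H_n$ by $\sum_{|n'-n|\le1}P_{n'}H_n$, which does not change $P_nH_n$, and used (F1).

### Improving (B2)

Duhamel's formula reads
$$u_n(t)=e^{it\Delta}P_n\phi-i\int_0^te^{i(t-t')\Delta}P_n(H_n+L_n)(t')\,dt'.$$
By (F1) and (F4), the free term contributes $O(\varepsilon_0)$ to the $Z$ norm. By (F4), (8) and Lemma 4, the term $H_n$ contributes $\lessapprox\varepsilon_0$.

To treat $L_n$, split $[0,T]$ into consecutive intervals $I_1,I_2,\dots$ of length $\tau_n$, the last possibly shorter, and put $I_0=\varnothing$. For $t\in I_j$, call $t'$ *recent* if $t'\in I_{j-1}\cup I_j$, and *distant* otherwise.

*Distant times.* By (F4) and (16), their contribution to $f_n(t)$ is
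$$\lesssim\sum_{i\le j-2}\frac{\tau_n^{1/2}\|L_n\|_{L^2(I_i;L^1)}}{(j-i-1)\tau_n}\lessapprox\frac{\ell\,\varepsilon^{k/2+1}}{|n|\,\tau_n^{1/2}}.$$
Since $\|1\|_{Y_n}\le2\tau_n^{1/2}$, the $Z$ norm of this contribution is $\lessapprox\ell M\varepsilon^{k/2+1}\lesssim\varepsilon_0$.

*Recent times.* By (15), we can write $L_n(t,x)=(\tilde a_n(t)+\tilde b_n(t))\Psi(t,x)$, where
$$\tilde a_n=\sum_{n'\sim n}a_{n'},\qquad\tilde b_n=\sum_{n'\sim n}b_{n'},\qquad|\Psi|\lesssim|v|^{2k}.$$
On $I=I_{j-1}\cup I_j$, consider the following linear operators on scalar functions of time:
$$\mathcal T_Ab(t)=\int_{t'\in I,\ t'<t}b(t')\,e^{i(t-t')\Delta}P_n(1_A\Psi)(t')\,dt'.$$
Lemma 6, (F1) and (10) give
$$\|\mathcal T_Ab\|_{L^2_tL^\infty_x\cap L^\infty_{t,x}}\lesssim\ell^{1/2}\varepsilon^2A^{k/2-2}\|b\|_{L^2(I)}.\tag{23}$$
On the other hand, (F4) and (10) give
$$\|\mathcal T_Ab\|_{L^\infty_{t,x}}\lesssim\ell\varepsilon^2A^{-2}\|b\|_{L^\infty(I)}.$$
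Riesz–Thorin interpolation, with $1/q=\theta/2$, yields
$$\|\mathcal T_Ab\|_{L^q_tL^\infty_x\cap L^\infty_{t,x}}\lesssim\ell^{1-\theta/2}\varepsilon^2A^{\theta k/2-2}\|b\|_{L^q(I)}.\tag{24}$$
Because $\theta k>4$, both (23) and (24) can be summed over dyadic $A\lessapprox\varepsilon$.

Apply (23) to $\tilde a_n$ and sum the squares over $j$. Apply (24) to $\tilde b_n$, noting that an interval of length $\tau_n$ meets at most three of the $I_j$. By (4), the resulting $Z$ norm is
$$\lessapprox\big(\ell^{1/2}\varepsilon^{k/2}+\ell^{1-\theta/2}\varepsilon^{\theta k/2}\big)\varepsilon\lesssim\varepsilon_0.$$
This improves (B2).

### Improving (B4)

Since $(1-S_M)F(S_{M_0}u)=0$, we have
$$(i\partial_t+\Delta)w=(1-S_M)(B+D),\qquad B=F(U)-F(S_{M_0}u).$$
Because $T\le\tau_{M_0}$, (B3) and (F3) give $\|U-S_{M_0}u\|_{X_0}\lesssim\varepsilon$ on all of $[0,T]$. So $\|B\|_{X'}\lessapprox\varepsilon^{k+1}$ by (11).

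Lemma 6 applies on $[0,T]$ with $\Omega=\{|n|>M\}$ for the Duhamel term. For the free term we use $\Omega=\{|n|\ge M\}$, since then $P_\Omega\phi^\sharp=\phi^\sharp$. With (13) and (4), this gives
$$\|w\|_X\lessapprox\varepsilon_0/M.$$

Now let $|y|\le1$. Since $B=S_{M_1}B$, (F1) gives $\|d_yB\|_{X'}\lessapprox|y|M\varepsilon^{k+1}\lesssim|y|\varepsilon_0$. Similarly $\|d_yU\|_\infty\lessapprox|y|M\varepsilon$. Every monomial of $D$ contains $w$ or $\bar w$. With $\tilde W=W+W(\cdot+y)$, it follows that
$$|d_yD|\lesssim\big(\tilde W+|w|+|w(\cdot+y)|\big)^{2k}|d_yw|+\big(\tilde W+|w|\big)^{2k-1}|w||d_yU|.$$
By (11), (12) and Hölder's inequality, the first term has $X'$ norm at most $(o(1)+C\eta^{2k})\|d_yw\|_X$. Using (12) with $q_1=8k/3$, the second has $X'$ norm
$$\lessapprox|y|M\varepsilon\big(\varepsilon^k/M+\varepsilon^{2k}\big)\lesssim|y|\varepsilon_0.$$
The constant in Lemma 6 is independent of $\ell$ and $\eta$. For small $\eta$ we can therefore absorb the first term, obtaining
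$$\|d_yw\|_X\le C\|d_y\phi^\sharp\|_2+C(\log\ell)^C|y|\varepsilon_0.$$
Since $\sigma,s<1$, integration in $y$ gives $\|w\|_{X^\sigma}\lessapprox\varepsilon_0$ and $\|w\|_{X^s}\le C\eta_0+o(1)$. This improves (B4) and completes the proof of Proposition 3. ∎

## 7. Proof of Theorems 1 and 2

By time reversal it suffices to consider $t\ge0$. Constants may now depend on $\phi$.

### Choice of scale

Let $\alpha=\frac1{k(k+1)}$ and define the frequency envelope
$$c_N=\sum_{N'\in2^{\mathbb Z}}\min(N/N',N'/N)^\alpha\|\phi_{N'}\|_{\dot H^s}.$$
Under the hypotheses of either theorem, $\sum_{N\ge1}c_N^r<\infty$, with $r=2$ in Theorem 1. Since the harmonic series diverges, $c_{2^j}\le j^{-1/r}$ for infinitely many $j$. Let $j\to\infty$ along these values, and set
$$N=2^j,\qquad\ell=j^{1+\delta},\qquad\lambda=N/M.$$
Then $e^\ell$ grows faster than every power of $N$, and $M=N^{o(1)}$. By (5),
$$M^{1/k}c_N=o(\varepsilon_0).\tag{25}$$

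Let $\phi^\lambda=u^\lambda(0)$. Summing over dyadic pieces gives
$$\|S_{M_1}\phi^\lambda\|_{\dot H^\rho}\lesssim M^{\rho-s}c_N\quad(\rho\ge s+\alpha),$$
$$\|(1-S_M)\phi^\lambda\|_{H^\rho}\lesssim M^{\rho-s}c_N\quad(0\le\rho\le s-\alpha).$$
We have $\dot H^{s+\alpha}\subset L^{p+1}$ and $\sigma\le s-\alpha$. In particular $E(S_{M_1}\phi^\lambda)\lesssim M^{2/k}c_N^2$. Also $\|(1-S_M)\phi^\lambda\|_{H^s}\to0$. By (25), $\phi^\lambda$ satisfies the inequalities assumed in Proposition 3 strictly when $j$ is large.

### Global existence

Approximate $\phi^\lambda$ in $\dot H^s$ by Schwartz functions. By continuous dependence and Fatou's lemma, the conclusions of Proposition 3 hold for $u^\lambda$ on the part of $[0,e^\ell]$ where it exists.

They bound $(1-S_M)u^\lambda$ in $L^{4k}_{t,x}$. By Bernstein's inequality they also bound $S_Mu^\lambda$ in $L^\infty_tL^{4k}_x$. So $u^\lambda$ exists on all of $[0,e^\ell]$, and $u$ exists on $[0,e^\ell/\lambda^2]$. Since $e^\ell/\lambda^2\to\infty$, this proves (a).

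### Scattering

We split the Duhamel integral into its distant and recent past, as in [DM]. Scattering is also deduced from (2) and long-time bounds in [W].

Let $\phi\in H^s$. Put $q_*=2k(k+1)$ and $\mathcal W=L^{q_*}_tL^{p+1}_x$. This norm is scale invariant, and $e^{it\Delta}\phi\in\mathcal W(\mathbb R)$ by the Strichartz and Sobolev inequalities. The dispersive estimate
$$\|e^{it\Delta}\|_{L^{(p+1)/p}\to L^{p+1}}\lesssim|t|^{-k/(k+1)}$$
and the Hardy–Littlewood–Sobolev inequality give, for any interval $I$,
$$\Big\|\int_{t'\in I,\ t'<t}e^{i(t-t')\Delta}F(z(t'))\,dt'\Big\|_{\mathcal W(\mathbb R)}\lesssim\|z\|_{\mathcal W(I)}^p.\tag{26}$$

On $[0,e^\ell]$, mass conservation and Proposition 3 give $\|u^\lambda\|_{L^\infty_tH^s_x}\lesssim N$. Since $s\ge1/2$, (2) gives $\|u^\lambda\|_{L^4_tL^8_x}\lesssim N$. By Bernstein's inequality and interpolation,
$$\|S_Mu^\lambda\|_{L^{q_1}_tL^{p+1}_x}\lesssim N^2\qquad(q_1\ge4).$$
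Proposition 3 bounds $(1-S_M)u^\lambda$ in the same norms for $q_1=p$ and $q_1=q_*$. Hence, on $[0,e^\ell]$,
$$\|u^\lambda\|_{L^p_tL^{p+1}_x}+\|u^\lambda\|_{\mathcal W}\lesssim N^2.\tag{27}$$
By pigeonholing, some interval $[t_1,t_2]\subset[e^\ell/2,e^\ell]$ of length $e^{\ell/2}$ satisfies
$$\|u^\lambda\|_{\mathcal W([t_1,t_2])}\lesssim N^2e^{-\ell/(2q_*)}=o(1).$$

Write Duhamel's formula from time $0$, and estimate its terms in $\mathcal W([t_2,\infty))$.

* The free term is $o(1)$, by scale invariance and $t_2/\lambda^2\to\infty$.
* The integral over $[t_1,t_2]$ is $o(1)$, by (26).
* The integral over $[0,t_1]$ is $\lesssim N^{2p}(t_2-t_1)^{\frac1{q_*}-\frac k{k+1}}=o(1)$, by (27) and the dispersive estimate.

So, uniformly in $t>t_2$,
$$\|u^\lambda\|_{\mathcal W([t_2,t])}\le o(1)+C\|u^\lambda\|_{\mathcal W([t_2,t])}^p.$$
For one sufficiently large $j$, a continuity argument gives $u\in\mathcal W([0,\infty))$.

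Finally, let $\tilde q=(p+1)/k$, so that $(\tilde q,p+1)$ is admissible. The fractional Leibniz rule gives
$$\|\langle\nabla\rangle^sF(u)\|_{L^{\tilde q'}_tL^{(p+1)/p}_x}\lesssim\|u\|_{\mathcal W}^{2k}\,\|\langle\nabla\rangle^su\|_{L^{\tilde q}_tL^{p+1}_x}.$$
Split $[0,\infty)$ into finitely many intervals on which the $\mathcal W$ norm is small. The Strichartz inequality then shows that both sides are finite on $[0,\infty)$. Hence $e^{-it\Delta}u(t)$ is Cauchy in $H^s$ as $t\to\infty$. This proves (b). ∎

## References

[CGT] J. Colliander, M. Grillakis, N. Tzirakis, *Tensor products and correlation estimates with applications to nonlinear Schrödinger equations*, Comm. Pure Appl. Math. 62 (2009), 920–968.

[CK] M. Christ, A. Kiselev, *Maximal functions associated to filtrations*, J. Funct. Anal. 179 (2001), 409–425.

[CKSTT] J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, *Almost conservation laws and global rough solutions to a nonlinear Schrödinger equation*, Math. Res. Lett. 9 (2002), 659–682.

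[CW] T. Cazenave, F. Weissler, *The Cauchy problem for the critical nonlinear Schrödinger equation in $H^s$*, Nonlinear Anal. 14 (1990), 807–836.

[D1] B. Dodson, *Global well-posedness and scattering for nonlinear Schrödinger equations with algebraic nonlinearity when $d=2,3$, $u_0$ radial*, arXiv:1405.0218.

[D2] B. Dodson, *Global well-posedness for the defocusing, cubic nonlinear Schrödinger equation with initial data in a critical space*, arXiv:2004.09618; see also arXiv:2110.06987.

[DM] B. Dodson, J. Murphy, *A new proof of scattering below the ground state for the 3D radial focusing cubic NLS*, Proc. Amer. Math. Soc. 145 (2017), 4859–4867.

[N] K. Nakanishi, *Energy scattering for nonlinear Klein–Gordon and Schrödinger equations in spatial dimensions 1 and 2*, J. Funct. Anal. 169 (1999), 201–225.

[SZ] Q. Su, Z. Zhao, *Global well-posedness and scattering for the three-dimensional defocusing cubic Schrödinger equation in $H^s$, $s>\frac12$*, arXiv:2609.24830.

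[T] T. Tao, *Nonlinear Dispersive Equations: Local and Global Analysis*, CBMS 106, AMS, 2006.

[W] J. Wang, *Global well-posedness and scattering for defocusing nonlinear Schrödinger equations on $\mathbb R^2$ at almost critical regularity*, arXiv:2612.17276.

[Y] X. Yu, *Global well-posedness and scattering for the defocusing $\dot H^{1/2}$-critical nonlinear Schrödinger equation in $\mathbb R^2$*, arXiv:1805.03230.
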